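\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,a4wide}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\al}{\textup{al}}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
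\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{setup}[equation]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Typical fake abelian surfaces over the rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Abelian varieties, indefinite quaternionic multiplication, paramodular conjecture, Galois covers, monodromy}

\begin{document}

\begin{abstract}
A fake abelian surface is an abelian fourfold over $\Q$ whose endomorphism algebra over $\Q$ is an indefinite quaternion division algebra. These fourfolds appear in the paramodular conjecture, but the known examples are restrictions of scalars and split over a quadratic field. We prove that infinitely many geometrically nonisogenous fake abelian surfaces acquire no new endomorphisms over an algebraic closure. This settles an existence question of Boxer, Calegari, Gee, and Pilloni. The analogous statement holds in every dimension divisible by $4$. The examples are factors of Jacobians of Galois covers of the line with a group of order $144$.
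\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $A$ be an abelian variety of dimension $g$ over $\Q$, and let $A^\al$ be its base change to an algebraic closure $\Q^\al$. There are two endomorphism algebras attached to $A$, namely $\End(A)_\Q \subseteq \End(A^\al)_\Q$. The smaller one acts on the tangent space of $A$, a $\Q$-vector space of dimension $g$. So if it is a quaternion division algebra over $\Q$, then
\begin{equation}\label{eq:four}
4 \mid g.
\end{equation}
In particular, quaternionic multiplication on an abelian surface is never defined over $\Q$, and the first case to consider is $g=4$. An abelian fourfold $A$ over $\Q$ is a \defi{fake abelian surface} if $\End(A)_\Q$ is an indefinite quaternion division algebra over $\Q$. Its $L$-function is then the square of an Euler product of degree $4$ with integer coefficients.

The paramodular conjecture of Brumer--Kramer \cite{BK14} originally matched nonlift paramodular newforms of weight $2$ having rational eigenvalues with abelian surfaces over $\Q$ having endomorphism ring $\Z$. Calegari observed that fake abelian surfaces must be included as well, and the conjecture was amended accordingly \cite{BK19}, \cite[Conjecture 10.4.3]{BCGP}. The examples that force this amendment are restrictions of scalars of surfaces with quaternionic multiplication over imaginary quadratic fields. They are not geometrically simple, and their Galois representations are induced.

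By analogy with the terminology for surfaces \cite{BPP}, call a fake abelian surface \defi{typical} if $\End(A^\al)_\Q=\End(A)_\Q$. Boxer--Calegari--Gee--Pilloni \cite[\S 10.4]{BCGP} raise the problem of the existence of such fourfolds.

\begin{question}\label{q:main}
Is there a typical fake abelian surface over $\Q$?
\end{question}

A negative answer would mean that the amendment is needed only for forms whose Galois representations have small image.

\subsection{Results}

We answer Question \ref{q:main} affirmatively, and show that \eqref{eq:four} is the only constraint on the dimension. Throughout, $D=(-1,3\,|\,\Q)$ is the quaternion algebra of discriminant $6$.

\begin{theorem}\label{thm:existence}
Let $g$ be a positive multiple of $4$. Then there are infinitely many abelian varieties $A$ of dimension $g$ over $\Q$, pairwise nonisogenous over $\Q^\al$, such that
\[ \End(A)_\Q=\End(A^\al)_\Q\simeq D. \]
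\end{theorem}

The examples come from Galois covers of $\PP^1$. Let $G$ be the central product of the binary tetrahedral group and the dicyclic group of order $12$. It is a central extension of $A_4\times S_3$ by $\{\pm1\}$, and $\M_2(D)$ is a simple factor of $\Q[G]$. Put
\begin{equation}\label{eq:data}
t=\frac{9(w^3-9w)}{w^2-1},\quad f_1=10-w^2,\quad f_2=9w^2+26w+1,\quad f_3=9w^2-26w+1.
\end{equation}
Then $\Q(w,\sqrt{f_1f_2},\sqrt{f_1f_3})$ is an $A_4$-extension of $\Q(t)$ with four branch points. We combine it with an $S_3$-extension branched at the same four points and at a fifth, moving, point. We prove that the compositum embeds in a $G$-extension, with no enlargement of the constant field. After a quadratic twist at $n-1$ further points, a primitive idempotent of $\M_2(D)$ cuts out of the Jacobian an abelian scheme $\calA$ over an open subset $U\subseteq\A^n_\Q$ (Definition \ref{def:family}).

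Theorem \ref{thm:existence} follows from the next statement about the fibres of $\calA$. We write $\MT(A)$ for the Mumford--Tate group of $A$, and $G_{A,\ell}$ for the Zariski closure of the image of its $\ell$-adic Galois representation.

\begin{theorem}\label{thm:main}
Let $n\geq1$ and $g=4n$. For all $s\in U(\Q)$ outside a thin set, and hence for a set of $s$ of density $1$ with respect to height, the fibre $A=\calA_s$ has dimension $g$ and satisfies:
\begin{enumerate}
\item[(i)] $\End(A)_\Q=\End(A^\al)_\Q\simeq D$;
\item[(ii)] $\MT(A)$ is a $\Q$-form of $\GSp_g$; and
\item[(iii)] $G_{A,\ell}=\MT(A)_{\Q_\ell}$ for every prime $\ell$.
\end{enumerate}
Furthermore, each $\Q^\al$-isogeny class contains $\calA_s$ only for a thin set of $s\in U(\Q)$.
\end{theorem}

For $g=4$ we obtain compatible systems of representations of $\Gal(\Q^\al\,|\,\Q)$ with Zariski dense image in $\GSp_4$, whose Frobenius polynomials are integral Weil polynomials of weight $1$, and which come from no abelian surface over any number field (Corollary \ref{cor:galois}).

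The closest earlier constructions known to us are the following.
\begin{itemize}
\item Fake abelian surfaces over $\Q$ are obtained by restriction of scalars in \cite[\S10.4]{BCGP} and \cite{BK19}. Further explicit examples of this kind are due to Schembri \cite{Sch} and Cremona--Demb\'el\'e--Pacetti--Schembri--Voight \cite{CDPSV}. None of them is typical.
\item Complex abelian fourfolds with endomorphism algebra $D$ exist by work of Shimura \cite{Shi}. Patrikis--Voloch--Zarhin \cite[\S4]{PVZ} specialize such fourfolds to number fields, but their argument does not control the field.
\end{itemize}

If the dimension is allowed to be large, a much easier version of our argument treats every quaternion algebra.

\begin{theorem}\label{thm:allquat}
Let $\Delta$ be a quaternion division algebra over $\Q$, definite or indefinite. Then for some $g$ there are infinitely many abelian varieties $A$ of dimension $g$ over $\Q$, pairwise nonisogenous over $\Q^\al$, with $\End(A)_\Q=\End(A^\al)_\Q\simeq\Delta$.
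\end{theorem}

\subsection{Context and discussion}

Polarized abelian fourfolds with an action of an order in $D$ are parametrized by Shimura threefolds. A sufficiently general rational point on such a threefold does not by itself answer Question \ref{q:main}. Every object has the automorphism $-1$, so a class in $\Br(\Q)[2]$ obstructs descent to the field of moduli.

For Galois covers this difficulty takes the form of a central embedding problem. The embedding problem is easy to solve when many branch points are allowed, which is why Theorem \ref{thm:allquat} is easy. In dimension $4$ there is very little room. By Lemmas \ref{lem:homology} and \ref{lem:group}, the dimension of our abelian variety is $-8$ plus a contribution of $2$ or $4$ from each branch point. The smaller contribution occurs only where the $A_4$-cover and the $S_3$-cover are both branched, with the same ramification index. The two covers must therefore share most of their branch points, and their lifting obstructions must agree over the ground field. The construction of such a pair over $\Q$ is the main point of the paper.

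\subsection{Strategy of proof}

The proof has an arithmetic part and a topological part. In the first, we use the class of Witt's quaternion embedding problem \cite{Wit} to write our obstruction as an element of $\Br(\Q(w))$, and we show that it vanishes by computing its residues and one of its values. In the second, we let moving branch points collide with constant ones. Each collision gives a nilpotent operator on homology, and these operators suffice to bound the endomorphism algebra and to determine the monodromy group. Hilbert irreducibility then transfers the result to rational fibres. All calculations can be checked by hand.

Several techniques are borrowed. The decomposition of a Jacobian under a group algebra is classical; see Lange--Recillas \cite{LR}. It was used to produce definite quaternionic multiplication by van Geemen--Verra \cite{vGV} and Donagi--Livn\'e \cite{DL}. To the best of our recollection, the idea of obtaining the indefinite algebra $D$ from Prym varieties is due to Nori and is reported in \cite[\S10.4]{BCGP}; no statement from there is needed below. Determining the generic endomorphisms of a family with quaternionic symmetry by comparing collisions of branch points, and then specializing, is the method of Cantoral-Farf\'an--Lombardo--Voight \cite[\S6]{CLV}. They treat hyperelliptic Jacobians with a definite algebra acting over $\Q(i)$. We work with Dehn twists in place of special fibres, using parabolic cohomology as in Dettweiler--Wewers \cite{DW}. The monodromy of families of quadratic twists, which underlies Theorem \ref{thm:allquat}, was studied extensively by Katz \cite{Kat02}.

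\subsection{Organization}

Section \ref{sec:prelim} collects facts on specialization and on the homology of Galois covers. In section \ref{sec:covers} we construct the family, and in section \ref{sec:endo} we compute its monodromy operators. Theorem \ref{thm:main} is proved in section \ref{sec:proof}. Section \ref{sec:final} contains the proof of Theorem \ref{thm:allquat} and some closing comments.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

All fields have characteristic $0$, and $\Gal_K$ is the absolute Galois group of $K$. For $a,b\in K^\times$ we write $(a,b)$ for the class of the quaternion algebra $(a,b\,|\,K)$ in $\Br(K)[2]=H^2(\Gal_K,\{\pm1\})$. This group is written additively. Recall that $(a,a)=(a,-1)$.

\subsection{Monodromy groups and specialization}

Let $A$ be a polarized abelian variety of dimension $g$ over $\Q$. Let $L(A)$ be the centralizer of $\End(A^\al)$ in the algebraic group of symplectic similitudes of $H_1(A(\C),\Q)$. We use the following known results.

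\begin{theorem}\label{thm:known}
With this notation:
\begin{enumerate}
\item[(a)] $G_{A,\ell}^0\leq\MT(A)_{\Q_\ell}\leq L(A)_{\Q_\ell}$ for every prime $\ell$.
\item[(b)] If $G^0_{A,\ell}=\MT(A)_{\Q_\ell}$ for one prime $\ell$, then the same is true for all primes.
\item[(c)] If $\End(A^\al)_\Q$ is an indefinite quaternion division algebra over $\Q$, then there is a symplectic space $W$ of dimension $g$ with $H_1(A(\C),\C)\simeq W^{\oplus2}$ and $L(A)_\C=\GSp(W)$, acting diagonally.
\end{enumerate}
\end{theorem}

\begin{proof}
See Deligne \cite[Proposition 2.9, Theorem 2.11]{Del82} for (a), Larsen--Pink \cite[Theorem 4.3]{LP} for (b), and Milne \cite[\S2]{Mil} for (c).
\end{proof}

Now let $U\subseteq\A^n_\Q$ be open and nonempty, and let $\calA\to U$ be a polarized abelian scheme. For $s\in U(\C)$, let $\frakg_s$ be the Lie algebra of the Zariski closure of the image of $\pi_1(U(\C),s)$ in $\GL(H_1(\calA_s(\C),\Q))$. It is semisimple \cite[Corollaire 4.2.9]{Del71}, and up to parallel transport it does not depend on $s$.

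\begin{proposition}\label{prop:special}
Fix a prime $\ell$ and an abelian variety $B$ over $\Q$. For all $s\in U(\Q)$ outside a thin set:
\begin{enumerate}
\item[(a)] $\frakg_s\otimes\Q_\ell\subseteq\Lie G_{\calA_s,\ell}$;
\item[(b)] $\End(\calA_s^\al)$ commutes with $\frakg_s$; and
\item[(c)] if $\frakg_s\neq0$, then $\calA_s^\al$ is not isogenous to $B^\al$.
\end{enumerate}
\end{proposition}

\begin{proof}
The \'etale fundamental group of $U$ acts on the Tate module of $\calA\times B$ through a compact $\ell$-adic Lie group. By Serre's form of Hilbert irreducibility \cite[\S10.6]{Ser}, for $s$ outside a thin set this group equals the image of $\Gal_\Q$ on the Tate module of $\calA_s\times B$. It contains the image of $\pi_1(U(\C),s)$, which acts trivially on the factor $B$. Hence the Lie algebra of its Zariski closure contains $(N,0)$ for all $N\in\frakg_s$. This gives (a).

Every endomorphism of $(\calA_s\times B)^\al$ commutes with an open subgroup of $\Gal_\Q$, and therefore with each $(N,0)$. This gives (b). It also shows that $fN=0$ for every homomorphism $f\colon\calA_s^\al\to B^\al$, which gives (c).
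\end{proof}

A finite union of thin sets is thin, and thin subsets of $\Q^n$ have density $0$ \cite[\S13.1]{Ser}.

\subsection{Galois covers and their homology}\label{ss:covers}

In the rest of this section $G$ is an arbitrary finite group. A \defi{$G$-cover} over a field $K$ is a morphism $X\to\PP^1_K$ of smooth projective geometrically connected curves which is Galois over $K$ with group $G$. It is given by a continuous homomorphism $\rho\colon\Gal_{K(t)}\to G$ whose restriction to $\Gal_{K^\al(t)}$ is surjective.

Let $V$ be a nontrivial simple $\Q[G]$-module and $\Delta=\End_G(V)$. Choose an idempotent $\varepsilon\in\Q[G]$ with $V\simeq\Q[G]\varepsilon$, and let $A_V\subseteq\Jac X$ be the image of a nonzero multiple of $\varepsilon$ lying in $\Z[G]$. The module $V$ is self-dual, so $\varepsilon\Q[G]\varepsilon\simeq\Delta^{\mathrm{op}}\simeq\Delta$. If $A_V\ne0$, we get an embedding
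\begin{equation}\label{eq:action}
\Delta\hookrightarrow\End(A_V)_\Q
\end{equation}
into the algebra of endomorphisms defined over $K$.

Suppose that $K=\C$. Number the branch points from $0$ to $d$ in any order, and let $\Pi$ be the fundamental group of their complement. A \defi{standard system} is a system of generators $\gamma_0,\dots,\gamma_d$ of $\Pi$ given by simple loops, disjoint away from the base point, such that $\gamma_r$ goes once around the $r$th branch point and $\gamma_0\cdots\gamma_d=1$. We write $\rho\colon\Pi\to G$ for the monodromy and put $m_r=\rho(\gamma_r)$.

Let $M$ be a finite-dimensional rational or real representation of $G$. A cocycle $c\colon\Pi\to M$ is \defi{parabolic} if $c(\gamma_r)\in(1-m_r)M$ for all $r$. Let $H(M)\subseteq H^1(\Pi,M)$ be the space of classes of parabolic cocycles. It does not depend on the standard system.

It helps to view a cocycle $c$ as an affine action of $\Pi$ on $M$, with $\gamma$ acting by
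\begin{equation}\label{eq:affine}
x\mapsto\rho(\gamma)x+c(\gamma).
\end{equation}
Then $c$ is parabolic if and only if each $\gamma_r$ has a fixed point, and $c$ is a coboundary if and only if $\Pi$ has a fixed point.

\begin{lemma}\label{lem:homology}
There is an isomorphism $H_1(A_V(\C),\Q)\simeq H(V)$. If $M^G=0$, then
\[ \dim H(M)=\sum_{r=0}^d\rk(1-m_r\,|\,M)-2\dim M. \]
\end{lemma}

\begin{proof}
By Poincar\'e duality and the self-duality of $V$,
\[ H_1(A_V(\C),\Q)=\varepsilon H_1(X,\Q)\simeq\Hom_G(V,H_1(X,\Q))\simeq(V\otimes H^1(X,\Q))^G. \]
Let $X^\circ\subset X$ be the preimage of the complement of the branch locus. Then $H^1(X,\Q)$ is the subspace of $H^1(X^\circ,\Q)$ of classes that vanish near each puncture. Since $(V\otimes H^1(X^\circ,\Q))^G=H^1(\Pi,V)$, the first claim follows.

For the second, the parabolic cocycles form the kernel of the map
\[ \bigoplus_r(1-m_r)M\to M,\qquad (c_r)_r\mapsto\sum_r m_0\cdots m_{r-1}c_r. \]
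A linear form vanishing on its image is invariant under $m_0$, then under $m_1$, and so on, hence is zero. So the map is surjective. The coboundaries form a space of dimension $\dim M$.
\end{proof}

\subsection{Colliding branch points}

Fix a standard system. A \defi{block} is a proper subset $I\subset\{0,\dots,d\}$ consisting of consecutive integers. Let $\eta_I$ be the product of the $\gamma_r$ with $r\in I$, in increasing order, and let $h_I=\rho(\eta_I)$. The element $\eta_I$ is represented by the boundary of a disc containing exactly the branch points indexed by $I$. The Dehn twist along this boundary, suitably oriented, acts on $\Pi$ by
\begin{equation}\label{eq:twist}
\gamma_r\mapsto\eta_I\gamma_r\eta_I^{-1}\quad(r\in I),\qquad\gamma_r\mapsto\gamma_r\quad(r\notin I).
\end{equation}
It carries our standard system to another one, which we say is obtained by \defi{twisting along $I$}.

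Let $F_I\subseteq M$ be the fixed space of $h_I$, and let $\pi_I\colon M\to F_I$ be the projection given by averaging over $\langle h_I\rangle$. Define
\[ \iota_I\colon F_I\to H(M),\qquad\lambda_I\colon H(M)\to F_I,\qquad N_I=\iota_I\lambda_I \]
as follows. The class $\iota_I(x)$ is represented by the cocycle with $c(\gamma_r)=(1-m_r)x$ for $r\in I$ and $c(\gamma_r)=0$ otherwise. This respects the relation in $\Pi$, because $c(\eta_I)=(1-h_I)x=0$. We put $\lambda_I(c)=\pi_I(c(\eta_I))$, which vanishes on coboundaries. Then $\lambda_I\iota_I=0$, so $N_I^2=0$. Twisting along a block disjoint from $I$ changes neither $\iota_I$ nor $\lambda_I$.

\begin{setup}\label{setup}
Let $X\to\PP^1$ be a $G$-cover over $\Q(s_1,\dots,s_n)$. Assume that its branch locus consists of some \defi{constant} points in $\PP^1(\Q^\al)$ and $n$ \defi{moving} points $t_1,\dots,t_n\in\Q(s_1,\dots,s_n)$ which are algebraically independent. Choose a nonempty open $U\subseteq\A^n_\Q$ over which the branch points stay distinct, $X$ extends to a smooth family of $G$-covers, and $A_V$ extends to a polarized abelian scheme $\calA$ with its action \eqref{eq:action}. For the cover above a point $s\in U(\C)$, a block is \defi{admissible} if at most one of its branch points is constant.
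\end{setup}

\begin{proposition}\label{prop:nilpotent}
In Setup \ref{setup}, let $I$ be an admissible block for any standard system. Then the operator $N_I$ on $H(V)$ belongs to $\frakg_s$.
\end{proposition}

\begin{proof}
Let $C$ be the configuration space of $n$ distinct ordered points in the complement of the constant branch points. Identify the disc attached to $I$ with a round disc, centred at its constant branch point if it has one. One full rotation defines a loop in $C$ whose monodromy is the Dehn twist $\tau$ of \eqref{eq:twist}.

The map $(t_1,\dots,t_n)\colon U_\C\to C$ is a dominant morphism of smooth connected varieties, so the image of $\pi_1(U(\C),s)$ has finite index in $\pi_1(C)$. Therefore, for some $e\geq1$, a loop in $U(\C)$ has as its monodromy a $G$-equivariant homeomorphism of $X_s$ covering $\tau^e$. After passing to a power, we may assume that this homeomorphism fixes the fibre over the base point of $\Pi$ pointwise and that $h_I^e=1$. The loop or its inverse then acts on $H(V)$ by $c\mapsto c\circ\tau^e$.

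Put $x=c(\eta_I^e)=(1+h_I+\dots+h_I^{e-1})c(\eta_I)=e\lambda_I(c)$. For $r\in I$ we have
\[ c(\eta_I^e\gamma_r\eta_I^{-e})=c(\gamma_r)+(1-m_r)x. \]
So the monodromy group contains the unipotent operator $1+eN_I$, whose logarithm is $eN_I$.
\end{proof}

Two blocks $I,J$, possibly for different standard systems, are \defi{linked} if $\lambda_J\iota_I$ and $\lambda_I\iota_J$ are both bijective.

\begin{lemma}\label{lem:linked}
Let $I$ be linked to some block, and let $\varphi\in\End H(M)$ commute with $N_I$. Then there is a unique $\varphi_I\in\End F_I$ with $\varphi\iota_I=\iota_I\varphi_I$ and $\lambda_I\varphi=\varphi_I\lambda_I$. If $J$ satisfies the same hypotheses as $I$, then
\begin{equation}\label{eq:intertwine}
\varphi_J\,\lambda_J\iota_I=\lambda_J\iota_I\,\varphi_I.
\end{equation}
\end{lemma}

\begin{proof}
The map $\iota_I$ is injective and $\lambda_I$ is surjective. Thus $\varphi$ preserves $\iota_I(F_I)$, the image of $N_I$, and this defines $\varphi_I$. From $\iota_I\lambda_I\varphi=\varphi\iota_I\lambda_I=\iota_I\varphi_I\lambda_I$ we get $\lambda_I\varphi=\varphi_I\lambda_I$. Both sides of \eqref{eq:intertwine} equal $\lambda_J\varphi\iota_I$.
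\end{proof}

\section{Covers with a group of order \texorpdfstring{$144$}{144}}\label{sec:covers}

In this section we construct the abelian scheme of Theorem \ref{thm:main}.

\subsection{The group}

Let $\HH$ be the real Hamilton quaternions. Consider the groups of unit quaternions
\[ T=\{\pm1,\pm i,\pm j,\pm k,\tfrac12(\pm1\pm i\pm j\pm k)\},\qquad C_6=\langle\tfrac12(1+\sqrt3\,i)\rangle,\qquad Q=C_6\cup C_6j. \]
We have $T/\{\pm1\}\simeq A_4$ and $Q/\{\pm1\}\simeq S_3$. From now until the end of section \ref{sec:proof}, let
\[ G=(T\times Q)/\langle(-1,-1)\rangle. \]
We write $[a,b]$ for the class of a pair, and $-1$ for $[1,-1]$. The group $G$ acts orthogonally on $\HH$ by $[a,b]x=ax\overline b$.

\begin{lemma}\label{lem:group}
\leavevmode
\begin{enumerate}
\item[(a)] There is a simple $\Q[G]$-module $V$ with $\End_G(V)\simeq D$ and $V\otimes\R\simeq\HH^{\oplus2}$.
\item[(b)] The fixed space in $\HH$ of an element $[a,b]\neq1$ has dimension $2$ if $a$ and $b$ have the same real part, and is zero otherwise.
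\end{enumerate}
\end{lemma}

\begin{proof}
The $\Q$-span of $T$ is $B_2=(-1,-1\,|\,\Q)$, ramified at $2$ and $\infty$. The $\Q$-span of $Q$ is $B_3=(-3,-1\,|\,\Q)$, ramified at $3$ and $\infty$. So $\Q[G]$ surjects onto $B_2\otimes B_3\simeq\M_2(D)$. Let $V$ be the simple module of this algebra, of dimension $8$. The simple module of $B_2\otimes B_3\otimes\R\simeq\M_4(\R)$ is $\HH$, which proves (a).

For (b), the equation $ax=xb$ has a nonzero solution exactly when the unit quaternions $a,b$ are conjugate, that is, have the same real part. In that case $a$ is not real, since $[a,b]\neq1$, and the solutions form a line over $\R(a)\simeq\C$.
\end{proof}

Let $Z=\{[1,\zeta]:\zeta\in C_6\}$. A \defi{half-turn} is an element of $G$ whose images in $A_4$ and in $S_3$ both have order $2$. Equivalently, it is $[a,b]$ with $a\in\{\pm i,\pm j,\pm k\}$ and $b\in C_6j$. A half-turn is an involution with a $2$-dimensional fixed space. It conjugates each element of $Z$ to its inverse, and its product with an element of $Z$ is again a half-turn.

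\subsection{Two covers with common branch points}

We start with the $A_4$-cover. Recall $t,f_1,f_2,f_3\in\Q(w)$ from \eqref{eq:data}.

\begin{lemma}\label{lem:A4}
The field $\Q(w,\sqrt{f_1f_2},\sqrt{f_1f_3})$ defines an $A_4$-cover of the $t$-line over $\Q$. It has inertia of order $2$ at $t=\pm\sqrt{10}$, inertia of order $3$ at $t=\pm27\sqrt{-3}$, and no other branch points. Moreover,
\begin{equation}\label{eq:product}
f_1f_2f_3=(10-t^2)(w^2-1)^2.
\end{equation}
\end{lemma}

\begin{proof}
The substitution $\sigma(w)=(w-3)/(w+1)$ has order $3$, and $t=9(w+\sigma w+\sigma^2w)$. So $\Q(w)$ is cyclic of degree $3$ over $\Q(t)$. It is ramified at the fixed points $w=\pm\sqrt{-3}$ of $\sigma$, where $t=\pm27\sqrt{-3}$. Expanding gives
\begin{equation}\label{eq:cyclic}
\sigma f_1=\frac{f_2}{(w+1)^2},\qquad\sigma f_2=\frac{4f_3}{(w+1)^2},\qquad\sigma f_3=\frac{16f_1}{(w+1)^2},
\end{equation}
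and both sides of \eqref{eq:product} equal $-81w^6+1468w^4-6581w^2+10$.

Thus the roots of $f_1f_2f_3$ are the six distinct points above $t=\pm\sqrt{10}$. The biquadratic extension of $\Q(w)$ remains of degree $4$ over $\Q^\al$, and it is ramified exactly at these six points. By \eqref{eq:cyclic}, $\sigma$ permutes its three quadratic subextensions cyclically. Hence it is Galois over $\Q(t)$ with group $A_4$.
\end{proof}

Fix $n\geq1$ and let $K=\Q(s_1,\dots,s_n)$. Let $Y$ be the projective conic $t^2-39v^2=10$, a double cover of the $t$-line branched at $\pm\sqrt{10}$. It has the $K$-point $P=(t_1,v_1)$, where
\[ t_1=\frac{7s_1^2+78s_1+273}{s_1^2-39},\qquad v_1=\frac{s_1^2+14s_1+39}{s_1^2-39}. \]
Indeed, $t_1+v_1\sqrt{39}=(7+\sqrt{39})(s_1+\sqrt{39})/(s_1-\sqrt{39})$ has norm $10$. Put $t_r=s_r$ for $2\leq r\leq n$, and let
\[ \kappa=\frac{(13t-81v)(t_1t-10-39v_1v)}{(13t+81v)(t_1t-10+39v_1v)}\in K(Y). \]
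The involution $v\mapsto-v$ inverts $\kappa$, so $\kappa+\kappa^{-1}\in K(t)$.

\begin{lemma}\label{lem:S3}
The splitting field of $x^3-3x-(\kappa+\kappa^{-1})$ over $K(t)$ defines an $S_3$-cover over $K$. It has inertia of order $2$ at $\pm\sqrt{10}$, inertia of order $3$ at $\pm27\sqrt{-3}$ and at $t_1$, and no other branch points. Its quadratic subextension is generated by $\sqrt{13(10-t^2)}$.
\end{lemma}

\begin{proof}
Since $13^3-3^7=10$, on $Y$ we have
\[ (13t-81v)(13t+81v)=\tfrac{10}{13}(t^2+3^7). \]
So the line $13t=81v$ meets $Y$ in two points $R_\pm$, lying above $t=\pm27\sqrt{-3}$. The line $t_1t-39v_1v=10$ is tangent to $Y$ at $P$. Writing a bar for the involution of $Y$, we find
\[ \operatorname{div}\kappa=R_++R_-+2P-\overline R_+-\overline R_--2\overline P. \]
Let $y^3=\kappa$. The extension $K^\al(Y)(y)$ of $K^\al(Y)$ is cyclic of degree $3$, ramified exactly at these six points. It is Galois over $K^\al(t)$ with group $S_3$, generated by $y\mapsto\omega y$ and $(v,y)\mapsto(-v,y^{-1})$, where $\omega$ is a primitive cube root of unity. This group acts faithfully on the roots $\omega^ry+\omega^{-r}y^{-1}$ of the cubic. So the cubic has Galois group $S_3$ over $K^\al(t)$, and therefore also over $K(t)$, with the stated ramification.

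Its discriminant is $-27(\kappa-\kappa^{-1})^2$, and $\kappa-\kappa^{-1}\in vK(t)^\times$. Up to squares in $K(t)$, this equals $-3(13v)^2=13(10-t^2)$.
\end{proof}

The two covers give a homomorphism
\[ \overline\rho\colon\Gal_{K(t)}\to A_4\times S_3. \]
The groups $A_4$ and $S_3$ have no nontrivial common quotient, so by Goursat's lemma $\overline\rho$ is surjective even on $\Gal_{K^\al(t)}$.

\subsection{The embedding problem}

\begin{proposition}\label{prop:lift}
The homomorphism $\overline\rho$ lifts to a continuous homomorphism $\Gal_{K(t)}\to G$.
\end{proposition}

\begin{proof}
The obstruction is an element of $\Br(K(t))[2]$. Since $[K(w):K(t)]=3$ is odd, it suffices to show that its restriction to $K(w)$ vanishes.

The class of $G$ in $H^2(A_4\times S_3,\{\pm1\})$ is the sum of the pullbacks of the classes of $T$ and $Q$. The extension $Q\to S_3$ is the pullback of $\Z/4\Z\to\Z/2\Z$ along the sign character. By Lemma \ref{lem:S3} and \eqref{eq:product}, it contributes
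\[ (13(10-t^2),-1)=(13f_1f_2f_3,-1)\in\Br(K(w)). \]
The image of $\Gal_{K(w)}$ in $A_4$ is the Klein four-group, whose preimage in $T$ is the quaternion group of order $8$. In terms of two distinct nontrivial characters $\chi,\chi'$, the class of this extension is $\chi^2+\chi\chi'+\chi'^2$, as this is the only class that is nonzero on all three subgroups of order $2$. So $T$ contributes
\[ (f_1f_2,-1)+(f_1f_2,f_1f_3)+(f_1f_3,-1)=(f_1f_2,f_1f_3)+(f_2f_3,-1). \]
The obstruction over $K(w)$ is therefore the image of
\[ \beta=(f_1f_2,f_1f_3)+(13f_1,-1)\in\Br(\Q(w)). \]

We claim that $\beta=0$. On $\A^1_\Q$ it is unramified away from the three closed points defined by $f_1,f_2,f_3$. Its residues at these points are the square classes of $f_2f_3$, $f_1f_3$, and $f_1f_2$, respectively. (At $f_1$ the two symbols have residues $-f_2f_3$ and $-1$.) The identity
\[ f_2f_3=39^2-(81w^2+152)f_1 \]
shows that the first residue is trivial. Applying $\sigma$ and using \eqref{eq:cyclic} gives
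\[ f_1f_3\equiv\bigl(\tfrac{39}{8}(w+1)^2\bigr)^2\pmod{f_2}, \]
so the second is trivial. The substitution $w\mapsto-w$ fixes $f_1$ and exchanges $f_2$ and $f_3$, so the third is trivial too.

By Faddeev's exact sequence \cite[Corollary 6.4.6]{GS}, $\beta$ comes from $\Br(\Q)$. It is thus equal to its value at $w=0$, which is
\[ (10,10)+(130,-1)=(10,-1)+(130,-1). \]
Both terms vanish, since $10=1^2+3^2$ and $130=3^2+11^2$.
\end{proof}

An arbitrary lift may have unwanted branch points, but they can be removed.

\begin{corollary}\label{cor:cover}
There is a $G$-cover $X\to\PP^1_K$ with exactly the following branch points and generators of inertia:
\begin{enumerate}
\item[(a)] at $\pm\sqrt{10}$, half-turns;
\item[(b)] at $\pm27\sqrt{-3}$, elements $[a,b]$ with $a$ and $b$ both of order $3$;
\item[(c)] at $t_1$, an element of $Z\smallsetminus\{\pm1\}$; and
\item[(d)] at $t_2,\dots,t_n$, the element $-1$.
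\end{enumerate}
\end{corollary}

\begin{proof}
Let $\rho$ be any lift of $\overline\rho$. The image of $\Gal_{K^\al(t)}$ contains one of $\pm[i,1]$, hence its square $-1$, hence all of $G$. So $\rho$ defines a $G$-cover. Conditions (a) and (c) follow from Lemmas \ref{lem:A4} and \ref{lem:S3}.

Let $x\neq t_1$ be a closed point of $\PP^1_K$ at which the inertia of $\overline\rho$ has order $e\in\{1,3\}$. The inertia of $\rho$ at $x$ has order $e$ or $2e$. Choose $f\in K(t)$ with divisor $x-(\deg x)\,t_1$, and multiply $\rho$ by the quadratic character attached to $\sqrt f$. This gives another lift. It exchanges the two possibilities at $x$, and leaves the inertia unchanged away from $x$ and $t_1$.

After finitely many such steps, the order is $2e$ at $t_2,\dots,t_n$ and is $e$ at all other such points $x$. This gives (b) and (d) and excludes further branch points.
\end{proof}

\begin{definition}\label{def:family}
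We let $\calA\to U$ be the abelian scheme attached by Setup \ref{setup} to the cover of Corollary \ref{cor:cover} and the module $V$ of Lemma \ref{lem:group}.
\end{definition}

By Lemmas \ref{lem:homology} and \ref{lem:group},
\begin{equation}\label{eq:dimension}
H_1(\calA_s(\C),\R)\simeq H(\HH)^{\oplus2},\qquad\dim H(\HH)=2+2+2+2+4n-8=4n.
\end{equation}
So $\calA$ has relative dimension $4n$, and \eqref{eq:action} gives $D\hookrightarrow\End(\calA_s)_\Q$ for every $s\in U(\Q)$.

\section{Endomorphisms and monodromy}\label{sec:endo}

Fix $s\in U(\C)$ and put $H=H(\HH)$. Let $\mathfrak n\subseteq\End H$ be the real Lie algebra generated by the operators $N_I$, for all admissible blocks $I$ of all standard systems. This section is devoted to the following result.

\begin{theorem}\label{thm:commutant}
Every endomorphism of $H$ commuting with $\mathfrak n$ is a scalar. Moreover, $\mathfrak n$ contains an operator of rank $1$ and square zero.
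\end{theorem}

\subsection{Choice of generators}

Number the branch points from $0$ to $n+3$ in the order
\[ \sqrt{10},\quad t_1,\dots,t_n,\quad-\sqrt{10},\quad27\sqrt{-3},\quad-27\sqrt{-3}. \]
For any standard system, Corollary \ref{cor:cover} says that $m_0=[a,b]$ and $m_{n+1}$ are half-turns, that $m_1=[1,\zeta]$ with $\zeta\in C_6\smallsetminus\{\pm1\}$, and that $m_2=\dots=m_n=-1$.

\begin{lemma}\label{lem:systems}
There are two standard systems with the same $\gamma_0,\dots,\gamma_n$, in which $m_{n+1}$ equals $[a',b']$ and $[a'',b']$ respectively, such that $a,a',a''$ are pairwise orthogonal and $b'\neq\pm b\zeta$.
\end{lemma}

\begin{proof}
Start with any system and twist $e$ times along $\{n+1,n+2\}$. This conjugates $m_{n+1}$ by the $e$th power of $m_{n+1}m_{n+2}$. The latter element has image of order $3$ in $A_4$, and its image in $S_3$ is a transposition different from that of $m_{n+1}$.

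Hence the image of the new $m_{n+1}$ in $A_4$ depends only on $e\bmod3$ and runs through all three involutions. Its image in $S_3$ depends only on $e\bmod2$ and takes two different values. Choose the parity of $e$ so that this image is not that of $b\zeta$. Then take the two classes modulo $3$ for which the image in $A_4$ is not that of $a$. Since $[a'',-b']=[-a'',b']$, we may use the same $b'$ in both cases.
\end{proof}

We work with the first system unless stated otherwise. For $1\leq r\leq n$ consider the admissible blocks
\[ I_r=\{0,\dots,r\},\qquad J_r=\{r,\dots,n+1\}. \]
Each $h_{I_r}$ and $h_{J_r}$ is a half-turn, so all of the spaces $F_{I_r},F_{J_r}$ are planes. Note that $h_{I_r}=\pm[a,b\zeta]$.

Let $b'_\perp$ be the component of $b'$ orthogonal to $b\zeta$. The six elements of $C_6j$ are the vertices of a regular hexagon of pure unit quaternions. As $b'\neq\pm b\zeta$, we have $|b'_\perp|=\sqrt3/2$.

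\subsection{Two anticommuting operators}

\begin{lemma}\label{lem:pairing}
Let $1\leq q\leq r\leq n$, and suppose that $z=m_q\cdots m_r\in Z$ is not $1$. Then $S\colon x\mapsto a'x\overline{b'_\perp}$ preserves $F_{I_r}$, and on this plane
\begin{equation}\label{eq:composite}
\lambda_{I_r}\iota_{J_q}\lambda_{J_q}\iota_{I_r}=-\frac\nu2\bigl(1-(-1)^{n-r}S\bigr)
\end{equation}
for a real number $\nu>0$. In particular, $I_r$ and $J_q$ are linked.
\end{lemma}

\begin{proof}
Write $I=I_r$ and $J=J_q$. Evaluating the cocycles $\iota_I(x)$ on $\eta_J$ and $\iota_J(x)$ on $\eta_I$ gives
\[ \lambda_J\iota_I=\pi_J(1-z),\qquad\lambda_I\iota_J=\pi_I\,h_Iz^{-1}(1-z)=-\pi_I(1-z^{-1}). \]
The operator $(1-z)(1-z^{-1})$ on $\HH$ is a positive scalar $\nu$. We have $\pi_J=(1+h_J)/2$, and $h_J$ conjugates $z$ to $z^{-1}$. Therefore
\[ (1-z^{-1})\pi_J(1-z)=\tfrac12\bigl(\nu+(1-z^{-1})^2h_J\bigr)=\tfrac\nu2(1-z^{-1}h_J). \]
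Here $z^{-1}h_J=m_{r+1}\cdots m_{n+1}=(-1)^{n-r}[a',b']$. To prove \eqref{eq:composite}, it remains to show that $\pi_I[a',b']=S$ on $F_I$.

Conjugation by $a$ negates $a'$, and conjugation by $b\zeta$ sends $b'$ to $b'-2b'_\perp$. So for $x\in F_I$,
\[ \pi_I[a',b']x=\tfrac12\bigl([a',b']+h_I[a',b']h_I^{-1}\bigr)x=\tfrac12\Bigl(a'x\overline{b'}-a'x\bigl(\overline{b'}-2\overline{b'_\perp}\bigr)\Bigr)=Sx. \]
Finally, $S^2=3/4$, so \eqref{eq:composite} is invertible. Since $F_I$ and $F_J$ have the same dimension, $I$ and $J$ are linked.
\end{proof}

\begin{corollary}\label{cor:scalar}
If $\varphi\in\End H$ commutes with $\mathfrak n$, then there is $\mu\in\R$ such that $\varphi_{I_r}=\mu$ and $\varphi_{J_r}=\mu$ for $1\leq r\leq n$. Moreover, $S$ has both eigenvalues $\pm\sqrt3/2$ on $F_{I_1}$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:pairing} with $q=r=1$. By Lemma \ref{lem:linked}, $\varphi_{I_1}$ commutes with $S$. Now repeat this for the second system of Lemma \ref{lem:systems}, which has the same maps $\iota_{I_1}$ and $\lambda_{I_1}$. We find that $\varphi_{I_1}$ also commutes with $S'\colon x\mapsto a''x\overline{b'_\perp}$.

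Since $a'a''=-a''a'$, we have $SS'=-S'S$. As $S^2=S'^2=3/4$, the operator $S$ has two distinct eigenlines in the plane $F_{I_1}$, and $S'$ exchanges them. So $\varphi_{I_1}$ is a scalar $\mu$.

The hypothesis $z\neq1$ of Lemma \ref{lem:pairing} holds when $q=1$, because then $z=\pm m_1$, and also when $q=r$. Thus consecutive members of the chain $I_1,J_1,I_r,J_r$ are linked, and \eqref{eq:intertwine} finishes the proof.
\end{proof}

\subsection{The commutant}

\begin{lemma}\label{lem:kernel}
The intersection of the kernels of the maps $\lambda_{I_r}$ and $\lambda_{J_r}$, for $1\leq r\leq n$, is zero.
\end{lemma}

\begin{proof}
Let $c$ be a parabolic cocycle killed by all of these maps, and let $\Pi$ act on $\HH$ by \eqref{eq:affine}. Put
\[ \eta_r=\gamma_0\cdots\gamma_r\quad(0\leq r\leq n),\qquad\eta'_r=\gamma_r\cdots\gamma_{n+1}\quad(1\leq r\leq n+1). \]
The condition $\lambda_I(c)=0$ says that $c(\eta_I)\in(1-h_I)\HH$, that is, that $\eta_I$ has a fixed point. The elements $\eta_0=\gamma_0$ and $\eta'_{n+1}=\gamma_{n+1}$ have fixed points because $c$ is parabolic. So each $\eta_r$ and each $\eta'_r$ has a fixed point and has a half-turn as its linear part. It therefore acts as an involution.

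For $1\leq r\leq n$, the element $\gamma_r$ has a unique fixed point $x_r$, since $1-m_r$ is invertible. We have
\[ \gamma_r=\eta_{r-1}^{-1}\eta_r=\eta'_r(\eta'_{r+1})^{-1}. \]
A product of two involutions is conjugated to its inverse by each of them. Hence $\eta_{r-1},\eta_r,\eta'_r,\eta'_{r+1}$ all fix $x_r$.

Consequently $\eta=\gamma_0\cdots\gamma_{n+1}=\eta_r\eta'_{r+1}$ fixes every $x_r$. Its linear part is $[aa',\pm b\zeta b']$. Here $aa'$ has real part $0$, whereas $\pm b\zeta b'\in C_6$ does not. By Lemma \ref{lem:group}(b), $\rho(\eta)$ has no nonzero fixed vector. So $x_1=\dots=x_n$, and this point is fixed by $\gamma_0,\dots,\gamma_{n+1}$. After changing $c$ by a coboundary, we may assume that $c(\gamma_r)=0$ for $r\leq n+1$.

It follows that $c(\gamma_{n+2}\gamma_{n+3})=0$, so that
\[ c(\gamma_{n+3})=-m_{n+2}^{-1}c(\gamma_{n+2})\in(1-m_{n+2})\HH\cap(1-m_{n+3})\HH. \]
This vector is orthogonal to the fixed planes of $m_{n+2}$ and $m_{n+3}$. These planes meet trivially, because $m_{n+2}m_{n+3}=\rho(\eta)^{-1}$. So they span $\HH$, and $c=0$.
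\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:commutant}}]
Let $\varphi$ commute with $\mathfrak n$, and take $\mu$ as in Corollary \ref{cor:scalar}. Then $\lambda_I(\varphi-\mu)=(\varphi_I-\mu)\lambda_I=0$ for each of the blocks $I=I_r,J_r$. By Lemma \ref{lem:kernel}, $\varphi=\mu$.

For the second statement, write $I=I_1$ and $J=J_1$. Since $N_I^2=0$, we have
\[ N_IN_JN_I=-\tfrac12[N_I,[N_I,N_J]]\in\mathfrak n. \]
By \eqref{eq:composite}, the operator $\iota_I(S-\sqrt3/2)\lambda_I$ is a linear combination of $N_I$ and $N_IN_JN_I$, so it lies in $\mathfrak n$. It has square zero because $\lambda_I\iota_I=0$. It has rank $1$ by Corollary \ref{cor:scalar}, as $\iota_I$ is injective and $\lambda_I$ is surjective.
\end{proof}

\section{Proof of main result}\label{sec:proof}

\subsection{Rational fibres}

We need one result on Lie algebras \cite[Theorem 1.4]{Kat90}: if $W$ is a complex vector space, then a semisimple Lie subalgebra of $\End W$ that acts irreducibly and is normalized by a unipotent pseudoreflection is $\mathfrak{sl}(W)$ or a full symplectic Lie algebra $\mathfrak{sp}(W)$.

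\begin{proof}[Proof of Theorem \textup{\ref{thm:main}}]
By \eqref{eq:dimension} the fibres have dimension $g=4n$. By Proposition \ref{prop:nilpotent}, $\frakg_s\otimes\R$ contains $\mathfrak n$, acting diagonally on $H_1(\calA_s(\C),\R)\simeq H^{\oplus2}$. Theorem \ref{thm:commutant} therefore shows that the commutant of $\frakg_s$ has dimension at most $4$, and that $\frakg_s\otimes\R$ contains an operator $N$ of rank $2$ and square zero.

Fix a prime $\ell_0$. Let $s\in U(\Q)$ lie outside the thin set of Proposition \ref{prop:special} for $\ell_0$ and $B=0$, and put $A=\calA_s$. Then
\[ D\hookrightarrow\End(A)_\Q\subseteq\End(A^\al)_\Q, \]
and the last algebra has dimension at most $4$ by Proposition \ref{prop:special}(b). This proves (i).

Write $H_1(A(\C),\C)\simeq W^{\oplus2}$ as in Theorem \ref{thm:known}(c). Monodromy preserves the polarization and the action of $D$, so $\frakg_s\otimes\C\subseteq\mathfrak{sp}(W)$. Its commutant on $W^{\oplus2}$ has dimension $4$, so its commutant on $W$ consists of scalars. Being semisimple, it acts irreducibly on $W$. The operator $N$ has rank $1$ on $W$, so $\exp N$ is a unipotent pseudoreflection normalizing $\frakg_s\otimes\C$. We conclude that $\frakg_s\otimes\C=\mathfrak{sp}(W)$.

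All endomorphisms of $A$ are defined over $\Q$, so $G_{A,\ell}\leq L(A)_{\Q_\ell}$ for every $\ell$. By Proposition \ref{prop:special}(a), $G_{A,\ell_0}$ contains the derived group of $L(A)_{\Q_{\ell_0}}$. The similitude character of the Galois representation is cyclotomic and so has infinite image. Since $L(A)$ is a form of $\GSp_g$, it follows that $G^0_{A,\ell_0}=L(A)_{\Q_{\ell_0}}$. Now Theorem \ref{thm:known}(a) gives $\MT(A)=L(A)$, which is (ii). By Theorem \ref{thm:known}(b), for every $\ell$ we have
\[ L(A)_{\Q_\ell}=G^0_{A,\ell}\leq G_{A,\ell}\leq L(A)_{\Q_\ell}, \]
which is (iii). The last assertion is Proposition \ref{prop:special}(c), with $B$ a rational fibre in the given isogeny class.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:existence}}]
If the fibres satisfying Theorem \ref{thm:main}(i) lay in finitely many $\Q^\al$-isogeny classes, then $U(\Q)$ would be a finite union of thin sets, which is impossible.
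\end{proof}

\subsection{Galois representations}

\begin{corollary}\label{cor:galois}
Let $A$ be a fourfold satisfying Theorem \textup{\ref{thm:main}(i)--(iii)}. For every prime $\ell$ there is a representation $r_\ell\colon\Gal_\Q\to\GSp_4(\Q_\ell^\al)$ with $V_\ell(A)\otimes\Q_\ell^\al\simeq r_\ell^{\oplus2}$, such that:
\begin{enumerate}
\item[(a)] $r_\ell$ has Zariski dense image and cyclotomic similitude character;
\item[(b)] for $p\neq\ell$ of good reduction, the characteristic polynomial of Frobenius at $p$ has coefficients in $\Z$, is independent of $\ell$, and has roots of absolute value $\sqrt p$; and
\item[(c)] for no number field $F$ is $r_\ell|_{\Gal_F}$ isomorphic to $V_\ell(B)\otimes\Q_\ell^\al$ with $B$ an abelian surface over $F$.
\end{enumerate}
\end{corollary}

\begin{proof}
The decomposition and (a) follow from Theorem \ref{thm:known}(c) and the equality $G_{A,\ell}=L(A)_{\Q_\ell}$. The polynomial in (b) is the unique monic square root of the Frobenius polynomial of $A$, which proves (b). If $B$ were as in (c), then $A_F$ would be isogenous to $B^2$ by Faltings's isogeny theorem \cite{Fal}. But $A^\al$ is simple, because $D$ is a division algebra.
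\end{proof}

\section{Other division algebras and final remarks}\label{sec:final}

\subsection{Quadratic twists}

Without a bound on the dimension, three moving branch points are enough to remove all unwanted endomorphisms.

\begin{proposition}\label{prop:schur}
Let $G_0$ be a finite group for which there is a $G_0$-cover over $\Q$. Let $V$ be a simple $\Q[G_0]$-module and $\Delta=\End_{G_0}(V)$. Then in some fixed dimension there are infinitely many abelian varieties $A$ over $\Q$, pairwise nonisogenous over $\Q^\al$, with $\End(A)_\Q=\End(A^\al)_\Q\simeq\Delta$.
\end{proposition}

\begin{proof}
Let $G=G_0\times\{\pm1\}$, with $-1$ acting on $V$ as a scalar. Adjoining $\sqrt{(t-s_1)(t-s_2)(t-s_3)}$ gives a $G$-cover over $\Q(s_1,s_2,s_3)$ as in Setup \ref{setup}. Give the moving points the indices $0,1,2$, so that $m_0=m_1=m_2=-1$.

Let $I=\{0,1\}$. For $2\leq r\leq d$, let $J_r$ be the block $\{1,2\}$ of the system obtained by twisting along $\{2,\dots,r\}$, and put $\delta_r=\gamma_3\cdots\gamma_r$, with $\delta_2=1$. These blocks are admissible, and $F_I=F_{J_r}=V$. Computing in the twisted system gives $\lambda_{J_r}\iota_I=2$ and $\lambda_I\iota_{J_r}=-2$. So $I$ and $J_r$ are linked. In particular $N_I\neq0$, so $H(V)\neq0$ and $\frakg_s\neq0$.

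For a cocycle $c$, let $x_0,x_1,x_2$ be the fixed points of $\gamma_0,\gamma_1,\gamma_2$ under the affine action. The twisted generator $(\gamma_2\delta_r)\gamma_2(\gamma_2\delta_r)^{-1}$ has fixed point $2x_2-\delta_r(x_2)$. Hence
\begin{equation}\label{eq:twistfunctionals}
\lambda_I(c)=2(x_0-x_1),\qquad\lambda_{J_r}(c)=2\bigl(x_1-2x_2+\delta_r(x_2)\bigr).
\end{equation}
It follows that $\lambda_{J_r}\iota_{J_2}=2(\rho(\delta_r)-1)$.

Let $\varphi$ commute with $\frakg_s$. By Lemma \ref{lem:linked}, $\varphi_{J_r}=\varphi_I$ for all $r$, and $\varphi_I$ commutes with each $\rho(\delta_r)$. These elements and $-1$ generate $G$, so $\varphi_I\in\Delta$.

Suppose that $\varphi_I=0$. Then every class in the image of $\varphi$ is killed by all the maps \eqref{eq:twistfunctionals}. For such a class $x_0=x_1=x_2=\delta_r(x_2)$ for all $r$, so $\Pi$ has a fixed point and the class is zero. Thus $\varphi\mapsto\varphi_I$ embeds the commutant of $\frakg_s$ in $\Delta$. We conclude from \eqref{eq:action} and Proposition \ref{prop:special}, as in section \ref{sec:proof}.
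\end{proof}

The groups used next are the standard ones in the Benard--Fields description of the Schur group of $\Q$; see \cite{Yam}.

\begin{proof}[Proof of Theorem \textup{\ref{thm:allquat}}]
For a prime $p$, let $m=p$ if $p$ is odd and $m=4$ if $p=2$. Let $e$ be the order of the cyclic group $(\Z/m\Z)^\times$. Put $G_p=\Z/m\Z\rtimes\Z/2e\Z$, where a generator of the second factor acts by a generator $\tau$ of $(\Z/m\Z)^\times$.

The cyclic algebra $(\Q(\zeta_m)/\Q,\tau,-1)$ is a quotient of $\Q[G_p]$. It splits at every finite prime other than $p$, since there the extension is unramified and $-1$ is a unit. It has invariant $1/2$ at $\infty$, since $-1$ is not a norm from $\C$. By reciprocity it has invariant $1/2$ at $p$.

Let $G_0$ be the product of the groups $G_p$ over the finite primes that ramify in $\Delta$. The tensor product of the corresponding cyclic algebras is a quotient of $\Q[G_0]$ and is a matrix algebra over $\Delta$. Moreover, $G_0$ is a semidirect product of two finite abelian groups, and every such group is the Galois group of a regular extension of $\Q(t)$ \cite[Chapter IV, \S2]{MM}. So Proposition \ref{prop:schur} applies.
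\end{proof}

\subsection{Final remarks}

\begin{remark}
The constants in \eqref{eq:data} can be explained as follows. Start from $f_1=\delta-w^2$ and define $f_2,f_3$ by \eqref{eq:cyclic}. Then
\[ f_2f_3\equiv(\delta+3)^2(\delta-1)(\delta-9)\pmod{f_1}, \]
so the residues in Proposition \ref{prop:lift} vanish whenever $(\delta-1)(\delta-9)$ is a nonzero square and $\delta\neq-3$. One also needs a constant Brauer class to vanish and a conic to have a rational point. The value $\delta=10$ meets all three requirements.
\end{remark}

\begin{remark}
The amended paramodular conjecture attaches to each fourfold of Corollary \ref{cor:galois} a newform of weight $2$ with rational eigenvalues. It therefore predicts infinitely many such newforms whose Galois representations have Zariski dense image in $\GSp_4$ and which correspond to no abelian surface. We do not prove that our fourfolds are modular. Because the argument uses Hilbert irreducibility, it also does not single out a specific parameter $s$ or a conductor. It would be interesting to find the smallest conductor of a typical fake abelian surface, and to know which discriminants other than $6$ occur in dimension $4$.
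\end{remark}

\begin{thebibliography}{CDPSV}

\bibitem[BCGP]{BCGP} G.~Boxer, F.~Calegari, T.~Gee, and V.~Pilloni, \emph{Abelian surfaces over totally real fields are potentially modular}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{134} (2021), 153--501.

\bibitem[BK14]{BK14} A.~Brumer and K.~Kramer, \emph{Paramodular abelian varieties of odd conductor}, Trans. Amer. Math. Soc. \textbf{366} (2014), 2463--2516.

\bibitem[BK19]{BK19} A.~Brumer and K.~Kramer, \emph{Corrigendum to ``Paramodular abelian varieties of odd conductor''}, Trans. Amer. Math. Soc. \textbf{372} (2019), 2251--2254.

\bibitem[BPP+]{BPP} A.~Brumer, A.~Pacetti, C.~Poor, G.~Tornar\'ia, J.~Voight, and D.~S.~Yuen, \emph{On the paramodularity of typical abelian surfaces}, Algebra Number Theory \textbf{13} (2019), 1145--1195.

\bibitem[CLV]{CLV} V.~Cantoral-Farf\'an, D.~Lombardo, and J.~Voight, \emph{Monodromy groups of Jacobians with definite quaternionic multiplication}, Proc. London Math. Soc., to appear.

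\bibitem[CDPSV]{CDPSV} J.~Cremona, L.~Demb\'el\'e, A.~Pacetti, C.~Schembri, and J.~Voight, \emph{On rational Bianchi newforms and abelian surfaces with quaternionic multiplication}, arXiv:1907.12103.

\bibitem[Del71]{Del71} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{40} (1971), 5--57.

\bibitem[Del82]{Del82} P.~Deligne, \emph{Hodge cycles on abelian varieties}, in: Hodge cycles, motives, and Shimura varieties, Lecture Notes in Math. 900, Springer, 1982, 9--100.

\bibitem[DW]{DW} M.~Dettweiler and S.~Wewers, \emph{Variation of local systems and parabolic cohomology}, Israel J. Math. \textbf{156} (2006), 157--185.

\bibitem[DL]{DL} R.~Donagi and R.~Livn\'e, \emph{Abelian varieties with quaternion multiplication}, arXiv:math/0507493.

\bibitem[Fal]{Fal} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

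\bibitem[vGV]{vGV} B.~van Geemen and A.~Verra, \emph{Quaternionic Pryms and Hodge classes}, Topology \textbf{42} (2003), 35--53.

\bibitem[GS]{GS} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Univ. Press, 2006.

\bibitem[Kat90]{Kat90} N.~M.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton Univ. Press, 1990.

\bibitem[Kat02]{Kat02} N.~M.~Katz, \emph{Twisted $L$-functions and monodromy}, Ann. of Math. Stud. 150, Princeton Univ. Press, 2002.

\bibitem[LR]{LR} H.~Lange and S.~Recillas, \emph{Abelian varieties with group action}, J. Reine Angew. Math. \textbf{575} (2004), 135--155.

\bibitem[LP]{LP} M.~Larsen and R.~Pink, \emph{Abelian varieties, $\ell$-adic representations, and $\ell$-independence}, Math. Ann. \textbf{302} (1995), 561--579.

\bibitem[MM]{MM} G.~Malle and B.~H.~Matzat, \emph{Inverse Galois theory}, Springer, 1999.

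\bibitem[Mil]{Mil} J.~S.~Milne, \emph{Lefschetz classes on abelian varieties}, Duke Math. J. \textbf{96} (1999), 639--675.

\bibitem[PVZ]{PVZ} S.~Patrikis, J.~F.~Voloch, and Yu.~G.~Zarhin, \emph{Anabelian geometry and descent obstructions on moduli spaces}, Algebra Number Theory \textbf{10} (2016), 1191--1219.

\bibitem[Sch]{Sch} C.~Schembri, \emph{Examples of genuine QM abelian surfaces which are modular}, arXiv:1804.07225.

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

\bibitem[Shi]{Shi} G.~Shimura, \emph{On analytic families of polarized abelian varieties and automorphic functions}, Ann. of Math. (2) \textbf{78} (1963), 149--192.

\bibitem[Wit]{Wit} E.~Witt, \emph{Konstruktion von galoisschen K\"orpern der Charakteristik $p$ zu vorgegebener Gruppe der Ordnung $p^f$}, J. Reine Angew. Math. \textbf{174} (1936), 237--245.

\bibitem[Yam]{Yam} T.~Yamada, \emph{The Schur subgroup of the Brauer group}, Lecture Notes in Math. 397, Springer, 1974.

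\end{thebibliography}

\end{document}
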